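\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\1}{\mathbf 1}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dd}{\mathrm d}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fP}{\mathfrak P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cV}{\mathcal V}
\newcommand{\cR}{\mathcal R}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cT}{\mathcal T}
\newcommand{\hn}{\widehat\nu}
\newcommand{\eps}{\varepsilon}
\newcommand{\braket}[1]{\left\langle #1\right\rangle}

\title{The critical scaling limit of the overlap in the Sherrington--Kirkpatrick model on the de Almeida--Thouless line}
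\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Sherrington--Kirkpatrick model with external field $h>0$ on the de Almeida--Thouless line, and in the window of width $N^{-1/3}$ on both sides of it. We prove that the array of rescaled overlaps $N^{1/3}(R_{ab}-q)$ converges in distribution as $N\to\infty$. The quenched overlap law and the rescaled spin-glass susceptibility also converge. The limit is universal: in a class of models that includes random fields, it depends only on the position in the window and on
\[
\lambda=2\,\E[\tanh^2Y\sech^4Y]\big/\E\sech^6Y ,
\]
where $Y$ is the replica-symmetric cavity field. The limiting array is not Gaussian, it satisfies an explicit system of Schwinger--Dyson equations, and it determines $\lambda$. The line therefore carries a continuum of distinct critical laws. The proof shows that, at criticality, adding one spin has the same effect as a dilation of the overlaps, up to a summable error.
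\end{abstract}

\section{Introduction}

\subsection{Model and main results}

For $\beta,h>0$ and independent standard Gaussian variables $g_{ij}$, the Sherrington--Kirkpatrick (SK) Hamiltonian on $\{-1,1\}^N$ is
\[
H_N(\sigma)\coloneqq\frac{\beta}{\sqrt{2N}}\sum_{i,j=1}^Ng_{ij}\sigma_i\sigma_j+h\sum_{i=1}^N\sigma_i .
\]
We denote by $\braket\cdot$ the average over independent samples $\sigma^1,\sigma^2,\ldots$ from the Gibbs measure, and set $\nu\coloneqq\E\braket\cdot$ and $R_{ab}\coloneqq N^{-1}\sum_i\sigma_i^a\sigma_i^b$. Throughout, $Z$ is a standard Gaussian variable. Let $q=q(\beta,h)$ be the unique solution of $q=\E\tanh^2Y$, where $Y=h+\beta\sqrt q\,Z$ (see \cite[Proposition 1.3.8]{Tal}), and put
\[
\alpha\coloneqq\beta^2\E\sech^4Y,\qquad
\gamma\coloneqq\beta^2(\E\sech^6Y)^{1/3},\qquad
\lambda\coloneqq\frac{2\,\E[\tanh^2Y\sech^4Y]}{\E\sech^6Y}.
\]
The de Almeida--Thouless (AT) line is the set $\{h>0,\ \alpha=1\}$. For $\alpha<1$, Kusuoka and Nakajima \cite{KN} showed that $\sqrt N(R_{12}-q)$ is asymptotically Gaussian, with a variance that blows up at the line. Our first theorem gives the limit law on the line and throughout the critical window. An \emph{array} is a symmetric family $(X_{ab})_{a\ne b}$.

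\begin{theorem}\label{thm:main}
Let $(\beta,h)$ be a point of the AT line, with constants $\gamma$ and $\lambda$, and let $t\in\R$. There is an exchangeable array $X^{\lambda,t}$, whose law depends only on $(\lambda,t)$, with the following property. Suppose that
\[
(\beta_N,h_N)=(\beta,h)+O(N^{-1/3}),\qquad \beta^2\gamma^{-2}N^{1/3}\bigl(\alpha(\beta_N,h_N)-1\bigr)\to t .
\]
Then, for the SK model at $(\beta_N,h_N)$ and with $q_N=q(\beta_N,h_N)$,
\begin{equation}\label{eq:main}
\bigl(\gamma N^{1/3}(R_{ab}-q_N)\bigr)_{a\ne b}\xrightarrow[N\to\infty]{\dd}X^{\lambda,t}\qquad\text{under }\nu,
\end{equation}
with convergence of all moments of order less than three. The random probability measure $\langle\delta_{\gamma N^{1/3}(R_{12}-q_N)}\rangle$ converges in distribution to a non-deterministic limit. Moreover,
\begin{equation}\label{eq:chi}
N^{-4/3}\sum_{i,j=1}^N\E\bigl(\braket{\sigma_i\sigma_j}-\braket{\sigma_i}\braket{\sigma_j}\bigr)^2\longrightarrow\frac{\E(X_{12}^{\lambda,t})^2}{3\gamma^2}\in(0,\infty).
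\end{equation}
\end{theorem}

A fixed point of the line corresponds to $t=0$. For $t>0$, the parameters $(\beta_N,h_N)$ eventually lie in the region where replica symmetry is broken.

We deduce Theorem~\ref{thm:main} from a quantitative universality theorem. A \emph{site} $\fs$ consists of a weight $w>0$ and the law of a bounded field $h$, such that the density $\wp$ of $Y=h+\sqrt w\,Z$, with $h$ and $Z$ independent, satisfies
\begin{equation}\label{eq:U}
y\mapsto\frac{\wp(y)+\wp(-y)}{2\cosh y}\quad\text{is nonincreasing on }[0,\infty).
\end{equation}
This condition is preserved by mixing laws of $h$. It holds when $h$ is symmetric and unimodal. It also holds for a constant $h$ with $|h|\le w$, since the function is then a multiple of $e^{-y^2/2w}\cosh(hy/w)/\cosh y$. Define $\lambda(\fs)$ from $Y$ as above, and let
\[
m(\fs)\coloneqq w\,\E\tanh^2Y,\qquad\omega_2(\fs)\coloneqq w^2\,\E\sech^4Y,\qquad\omega_3(\fs)\coloneqq w^3\,\E\sech^6Y .
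\]
For a list of sites $\fs_1,\dots,\fs_N$, we write $m,\omega_2,\omega_3$ for the sums of these quantities over the list. A \emph{system} $\fA$ is such a list together with a coupling $J\in(0,1/m]$. Its Hamiltonian is
\begin{equation}\label{eq:H}
H(\sigma)\coloneqq\sqrt{J/2}\sum_{i,j=1}^N\sqrt{w_iw_j}\,g_{ij}\sigma_i\sigma_j+\sum_{i=1}^N\bigl(h_i+\sqrt{(1-Jm)w_i}\,z_i\bigr)\sigma_i ,
\end{equation}
where the $z_i$ are standard Gaussian and all the random variables are independent. Set
\begin{equation}\label{eq:X}
S_{ab}\coloneqq\sum_{i=1}^Nw_i\sigma_i^a\sigma_i^b-m,\qquad X_{ab}\coloneqq\frac{\omega_3^{1/3}}{\omega_2}S_{ab},\qquad t\coloneqq\frac{\omega_2-1/J}{\omega_3^{2/3}} .
\end{equation}
The SK model is the case $w_i=\beta^2q$, $h_i=h$, $J=1/m$. We check \eqref{eq:U} for it in Section~\ref{sec:SK}.

A site is \emph{$L$-bounded} if $L^{-1}\le w\le L$ and $|h|\le L$. A system is \emph{$(\lambda,L)$-critical} if its sites are $L$-bounded, $|t|\le L$, and
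\begin{equation}\label{eq:defect}
\sum_{i=1}^Nd(\fs_i)\le LN^{2/3},\qquad d(\fs)\coloneqq|\lambda(\fs)-\lambda|+\bigl(m(\fs)-\omega_2(\fs)\bigr)_+ .
\end{equation}
Let $\Lambda$ be the set of values $\lambda(\fs)$ of sites with $m(\fs)\le\omega_2(\fs)$. A \emph{test function of $k$ replicas} is a $C^3$ function of $(X_{ab})_{a<b\le k}$ that is bounded by one together with its derivatives up to order three.

\begin{theorem}\label{thm:univ}
For every $\lambda\in\Lambda$ there are exchangeable arrays $X^{\lambda,t}$, $t\in\R$, with laws weakly continuous in $t$, such that the following holds. For every $(\lambda,L)$-critical system with $N$ sites and parameter $t$, and every test function $f$ of $k$ replicas,
\begin{equation}\label{eq:rate}
\bigl|\nu[f(X)]-\E f(X^{\lambda,t})\bigr|\le C_{\lambda,L,k}\,N^{-1/9}.
\end{equation}
\end{theorem}

For example, the theorem applies at the critical point of the SK model with independent, identically distributed fields that are centered Gaussian, or bounded, symmetric and unimodal. Two such models with the same $\lambda$ have the same limit. The last theorem describes this limit.

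\begin{theorem}\label{thm:limit}
Let $\lambda\in\Lambda$, $t\in\R$ and $X=X^{\lambda,t}$.
\begin{enumerate}
\item[(i)] For $k\ge2$ and every test function $f$ of $k$ replicas,
\begin{gather}
\E\Bigl[f\Bigl(\sum_{b=2}^kX_{1b}-kX_{1,k+1}\Bigr)\Bigr]=0,\label{eq:GG}\\
\sum_{a<b\le k}P_{ab}\,\E\,\partial_{ab}f+\E\Bigl[f\Bigl(tX_{12}+\mathcal B+\lambda X_{12}^2-(1-\lambda)\Bigl(\frac{\mathcal A_1+\mathcal A_2}2+\mathcal A\Bigr)\Bigr)\Bigr]=0.\label{eq:SD}
\end{gather}
Here $P_{ab}$ equals $3$, $\frac32$ or $1$ when $\{a,b\}\cap\{1,2\}$ has two, one or no elements, and
\begin{gather*}
\mathcal B=\sum_{a=3}^kX_{1a}X_{2a}-kX_{1,k+1}X_{2,k+1},\qquad
\mathcal A_a=\sum_{b\le k,\,b\ne a}X_{ab}^2-kX_{a,k+1}^2,\\
\mathcal A=\sum_{a<b\le k}X_{ab}^2-k\sum_{a\le k}X_{a,k+1}^2+\frac{k(k+1)}2X_{k+1,k+2}^2 .
\end{gather*}
\item[(ii)] The finite-dimensional marginals of $X$ have densities, and $X$ is not a Gaussian array.
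\item[(iii)] If $\theta X^{\lambda,t}$ has the law of $X^{\lambda',t'}$ for some $\theta\ne0$, then $\lambda=\lambda'$.
\end{enumerate}
\end{theorem}

The AT line is a continuous curve ending at $(1,0)$ by \cite[Proposition 1.2]{Lop}. The function $\lambda$ is positive and continuous on it, and tends to zero at that endpoint because $q$ does. By (iii), the line thus carries a continuum of limit laws, no two of which differ by a change of scale.

We do not obtain a closed formula for $X^{\lambda,t}$, and we do not claim that \eqref{eq:GG}--\eqref{eq:SD} have only one solution. The exponent $1/9$ has not been optimized.

\subsection{Background and previous research}

De Almeida and Thouless \cite{AT} located the line $\alpha=1$ as the place where the replica-symmetric solution of \cite{SK} loses its stability. Building on Guerra's bound \cite{Gue}, Toninelli \cite{Ton} proved that this solution fails for $\alpha>1$. Lopatto \cite{Lop} proved that it is correct for $\alpha\le1$, using the Parisi formula \cite{TalP}. Gaussian fluctuations of the overlap at high temperature go back to Talagrand \cite{Tal} and to Guerra and Toninelli \cite{GT}, and \cite{KN} covers the open region $\alpha<1$.

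At the zero-field critical point $(1,0)$, Talagrand conjectured that $N^{2/3}\nu[R_{12}^2]$ converges \cite[Conjecture 11.7.5]{Tal}. Du and Huang first established this order of magnitude \cite{DH1}. They then proved the conjecture and expressed the limiting overlap law through the Airy$_1$ process \cite{DH2}. This is the result closest to ours. Its proof compares the Ising model with the zero-field spherical model, which is governed by the eigenvalues of a Gaussian orthogonal matrix.

For $h>0$, physicists describe the transition by the formal weight
\begin{equation}\label{eq:formal}
\exp\Bigl(\frac t4\Tr X^2+\frac16\Tr X^3+\frac\lambda6\sum_{a\ne b}X_{ab}^3\Bigr)
\end{equation}
on $n\times n$ arrays with zero row sums, with $n\to0$; see Bray and Roberts \cite{BR}. The last term is absent at zero field, and it is not a function of the spectrum of $X$. The ratio $\lambda$ is also predicted to control the critical dynamics \cite{CFL}. Finite-size scaling at the AT transition has been studied numerically in \cite{BC,PRT,AKL}. To our knowledge, no limit law for the overlap was known at any point of the AT line with $h>0$.

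\subsection{Outline of the proof: adding a spin is a dilation}

The heuristic is as follows. In terms of $R_{ab}-q$, the exponent in \eqref{eq:formal} at $t=0$ is $N$ times a homogeneous cubic polynomial. Passing from $N$ to $N+1$ should therefore be undone by a dilation by $(1+1/N)^{1/3}$.

We prove this statement directly for the Gibbs measure. A third-order cavity expansion gives the change of $\nu[f(X)]$ when a site is added. A second expansion gives an approximate integration by parts formula for the overlaps. When it is applied to the dilation field, it cancels the whole term of order $1/N$ in the first expansion. For identical sites, the result is
\begin{equation}\label{eq:outline}
\bigl|\nu_{N+1}[f(X)]-\nu_N[f(X)]\bigr|\le CN^{-4/3}\,\nu_N\bigl[(1+|X_{12}|)^4\bigr].
\end{equation}
If the right-hand side is summable, then $\nu_N[f(X)]$ is a Cauchy sequence, and no candidate for the limit is needed. The added site may be of a different type, provided that its value of $\lambda$ is nearly the same. This gives universality, in the manner of Lindeberg's replacement argument.

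To bound the fourth moment, let $\Delta$ be the gap between $\E\log\cZ$ and its replica-symmetric value, where $\cZ$ is the partition function. We show that
\[
\nu(|X_{12}|\ge y)\le C(\Delta+\log N)\,y^{-3}.
\]
Gaussian concentration cannot give this, because $\log\cZ$ fluctuates on the scale $\sqrt N$. Instead, we run one Guerra--Talagrand interpolation for a sum of fractional powers of $\cZ$ and of the constrained two-replica partition functions, so that their common fluctuations cancel. Finally, the computation behind \eqref{eq:outline} also controls the increments of $\Delta$, and an induction on $N$ yields $\Delta=O(\log N)$.

Several ingredients are borrowed. The rough bounds in Sections~\ref{sec:global} and~\ref{sec:rough} adapt the argument of \cite{KN}, which follows \cite{TalP}, and Lemma~\ref{lem:Lop} is taken from \cite{Lop}. The one-spin interpolation is Talagrand's \cite[Chapter 1]{Tal}, and comparing free energies of consecutive sizes is the scheme of \cite{ASS}. Fractional moments with exponents tending to zero are used for the zero-field free energy in \cite{AL}. A cubic cost for constrained overlaps was predicted in \cite{FPV}.

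\subsection{Organization of the paper}

Section~\ref{sec:coer} bounds constrained partition functions, and Section~\ref{sec:conc} turns these bounds into overlap tails. Section~\ref{sec:cav} contains the cavity expansions. Theorems~\ref{thm:univ} and~\ref{thm:main} are proved in Section~\ref{sec:exist}, and Theorem~\ref{thm:limit} in Section~\ref{sec:prop}. The appendices contain the interpolation bound and a one-site Taylor expansion.

From now on all sites are $L$-bounded. Positive constants $c,C$, and those implicit in $O(\cdot)$, depend only on $L$, $\lambda$ and the number of replicas involved. We take $N$ larger than such a constant, since \eqref{eq:rate} is trivial otherwise. For each site, $m(\fs)$, $\omega_2(\fs)$, $\omega_3(\fs)$ and $\lambda(\fs)$ lie in $[c,C]$. In particular $J\le C/N$, and $J\omega_2=1+O(N^{-1/3})$ when $|t|\le L$. We put $\lambda(\fA)\coloneqq\omega_3^{-1}\sum_i\omega_3(\fs_i)\lambda(\fs_i)$.

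\section{Two-replica coercivity}\label{sec:coer}

Let $W=\sum_iw_i$. The Gaussian part of \eqref{eq:H} has covariance
\begin{equation}\label{eq:cov}
\tfrac J2S_{12}^2+S_{12}+m-\tfrac J2m^2 .
\end{equation}
With $\cZ=\sum_\sigma e^{H(\sigma)}$, define
\[
\Phi\coloneqq\sum_i\E\log2\cosh Y_i+\frac J4(W-m)^2,\qquad\Delta\coloneqq\Phi-\E\log\cZ .
\]
For fixed sites, Gaussian integration by parts gives
\begin{equation}\label{eq:Delta}
\partial_J\Delta=\tfrac14\nu[S_{12}^2],\qquad\Delta|_{J=0}=0 .
\end{equation}
For an integer $v$, let $\cZ_v$ be the sum of $e^{H(\sigma^1)+H(\sigma^2)}$ over the pairs with $|S_{12}-v|\le1$. Let $\cV$ be the set of $v$ for which such a pair exists. Then $|\cV|\le CN$.

\subsection{A one-site inequality}

Let $\mathsf T_u\varphi(y)\coloneqq e^{-u/2}\,\E[(\varphi\cosh)(y+\sqrt uZ)]/\cosh y$. This semigroup has generator $\frac12\partial_y^2+\tanh y\,\partial_y$, which maps $\tanh^2$ to $\sech^4$, and $\sech^4$ to $4\tanh^2\sech^4-2\sech^6$.

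\begin{lemma}\label{lem:Lop}
Every site satisfies $\E\,\mathsf T_u\sech^4(Y)\le e^{-u/2}\,\E\sech^4Y$ for $u\ge0$. Consequently $\lambda(\fs)\le2/3$.
\end{lemma}

\begin{proof}
Let $\varpi$ be the even function in \eqref{eq:U}, and let $\varphi_u$ be the density of $\sqrt uZ$. Then
\[
\E\sech^4Y-e^{u/2}\E\,\mathsf T_u\sech^4(Y)=\frac12\iint\varphi_u(y-y')\bigl(\varpi(y)-\varpi(y')\bigr)\bigl(\sech^3y-\sech^3y'\bigr)\,\dd y\,\dd y' ,
\]
and the integrand is nonnegative. Differentiate the resulting inequality at $u=0$ and divide by $\E\sech^6Y$. This gives $2\lambda(\fs)-2\le-\frac12(1+\lambda(\fs)/2)$, that is, $\lambda(\fs)\le 2/3$.
\end{proof}

\subsection{A Guerra--Talagrand bound for several partition functions}

Fix $p\in(0,1]$ and $\delta\in[0,Jm]$. Let $Y_i^\delta=h_i+\sqrt{w_i(1-\delta)}\,z_i'$, with independent standard Gaussian variables $z_i'$. There are two kinds of \emph{trial}.
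\begin{itemize}
\item A trial for $\cZ_v$ consists of numbers $D_1,D_2,\theta$ such that $\Gamma=\bigl(\begin{smallmatrix}\delta+D_1&\delta+D_2\\\delta+D_2&\delta+D_1\end{smallmatrix}\bigr)$ is positive semidefinite. We set $k=2$ and $e=Jv-D_2-\theta$.
\item A trial for $\cZ$ consists of a number $D_1\ge-\delta$. We set $k=1$, $\Gamma=(\delta+D_1)$ and $D_2=\theta=e=0$.
\end{itemize}
In both cases let $x=p/k$, and let $\zeta\in\R^k$ be centered Gaussian with covariance $\Gamma$. Define
\begin{align}
\psi_i(y)&\coloneqq\frac1p\log\E_\zeta\Bigl[\Bigl(\sum_{\eps\in\{\pm1\}^k}\exp\Bigl(\sum_{l\le k}\eps_l(y+\sqrt{w_i}\,\zeta_l)+\theta w_i\eps_1\eps_k\Bigr)\Bigr)^x\Bigr]-\frac{w_iD_1}2,\notag\\
\varrho_j&\coloneqq(x-1)(D_1^j+D_2^j)+(D_2+\theta)^j-p(-\delta)^j,\qquad j=1,2,3,\notag\\
\fP&\coloneqq\frac J4(W-m)^2+\sum_i\psi_i(Y_i^\delta)-\frac m2\varrho_1+\frac{e^2-\varrho_2}{4J}.\label{eq:P}
\end{align}
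Note that $\fP$ is a random variable. All the trials below have parameters bounded by $C$.

\begin{lemma}\label{lem:GT}
Consider finitely many trials, indexed by $\ell$, with the same $p$, $\delta$ and variables $Y_i^\delta$. Let $\cZ_{(\ell)}$ be their partition functions. For all real numbers $\upsilon_\ell$,
\[
\frac1p\,\E\log\sum_\ell\exp\Bigl(p\Bigl(\upsilon_\ell+\frac1{k_\ell}\log\cZ_{(\ell)}\Bigr)\Bigr)\le\frac1p\,\E\log\sum_\ell\exp\bigl(p(\upsilon_\ell+\fP_\ell)\bigr)+C .
\]
In particular, $\E\log\cZ_v\le2\,\E\fP+C$ for every trial for $\cZ_v$.
\end{lemma}

\begin{lemma}\label{lem:exp}
Suppose that $\varrho_1=0$ and $\delta,|D_1|,|D_2|,|\theta|\le A\le1/2$. The following hold uniformly in $p\in(0,1/2]$.
\begin{enumerate}
\item[(a)] $\psi_i(y)=\log2\cosh y+\frac12w_i\delta\sech^2y+O(A^2)$, uniformly in $y$.
\item[(b)] If $k=1$, then $\E\psi_i(Y_i^\delta)=\E\log2\cosh Y_i+\frac14\omega_2(\fs_i)\varrho_2+O(pA^3)$.
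\item[(c)] If $k=2$, then
\[
\E\psi_i(Y_i^\delta)=\E\log2\cosh Y_i+\tfrac14\omega_2(\fs_i)\varrho_2+\tfrac16\omega_3(\fs_i)\bigl(\cT+\lambda(\fs_i)\varrho_3\bigr)+O(A^4),
\]
where
\begin{equation}\label{eq:T}
\cT\coloneqq\frac{x-1}{2x}\bigl((\theta-D_1)^3-(\theta+D_1)^3\bigr)+\frac1{2x}\bigl(x(D_1-D_2)-\theta-D_1\bigr)^3 .
\end{equation}
\end{enumerate}
\end{lemma}

These lemmas are proved in Appendices~\ref{app:GT} and~\ref{app:exp}.

\subsection{A global bound}\label{sec:global}

Put $\tau\coloneqq1-J\omega_2$. In this subsection, $J$ may be far below its critical value.

\begin{proposition}\label{prop:global}
There is $c_0>0$ such that, if $t\le L$, $v\in\cV$ and $v\ge-2m-c_0N$, then
\[
\E\log\cZ_v\le2\Phi-cN(\tau_+s+s^2)^2+C,\qquad s=|v|/N .
\]
\end{proposition}

\begin{proof}
Let $g=J|v|$. For $v\ge0$, take $p=1$, $\delta=0$ and $D_1=D_2=g$. For $-2m\le v<0$, take $\delta=Jm$, $D_1=0$ and $D_2=-g$, and let $p\downarrow0$. In both cases, \eqref{eq:P} becomes
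\[
\fP=\frac J4(W-m)^2+\sum_i\psi_i(Y_i^\delta)-\frac\theta2(m+v).
\]
At $\theta=0$ we have $\E\psi_i(Y_i^\delta)=\E\log2\cosh Y_i$. Since $|\partial_\theta^2\psi_i|\le C$, Lemma~\ref{lem:GT} gives
\begin{equation}\label{eq:slope}
\E\log\cZ_v\le2\Phi+\theta(G-m-v)+CN\theta^2+C,\qquad G\coloneqq2\sum_i\E\,\partial_\theta\psi_i(Y_i^\delta)\big|_{\theta=0}.
\end{equation}

If $v\ge0$, then $G=\sum_iw_i\E\,\mathsf T_{w_ig}\tanh^2(Y_i)$. As $g\le C$, Lemma~\ref{lem:Lop} yields
\[
G\le m+\sum_i\omega_2(\fs_i)\int_0^ge^{-w_iu/2}\,\dd u\le m+\omega_2g-cNg^2 .
\]
If $v<0$, then $G=\sum_iw_i\E\tanh Y_i'\tanh Y_i''$. Here $Y_i'$ and $Y_i''$ are copies of $Y_i$ that share $h_i$ and whose Gaussian parts have correlation $1-g$. By Gaussian integration by parts,
\[
-\partial_gG=\sum_iw_i^2\,\E\sech^2Y_i'\sech^2Y_i''.
\]
This is at most $\omega_2$ for $g\in[0,2]$, by the Cauchy--Schwarz inequality. For $g\le1$, the Hermite expansion bounds it by $\omega_2-g\sum_iw_i^2\E\Var(\sech^2Y_i\mid h_i)\le\omega_2-cNg$. Hence $G\ge m-\omega_2g+cNg^2$ for $g\in[0,2]$.

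In both cases,
\[
-\operatorname{sgn}(v)(G-m-v)\ge\tau|v|+cNJ^2v^2 .
\]
Either $\tau\ge1/2$ or $JN\ge c$, and always $\tau\ge-CN^{-1/3}$. So the right-hand side is at least $cN(\tau_+s+s^2)$, unless $\tau<0$ and $s\le CN^{-1/3}$. In that exceptional case, $\theta=0$ in \eqref{eq:slope} proves the claim. Otherwise, take $\theta$ to be a small multiple of $\operatorname{sgn}(v)(\tau_+s+s^2)$.

This calculation also applies to the real value $v=-2m$, where it gives $\E\fP\le\Phi-cN$. Use that trial for $-2m-c_0N\le v<-2m$. Only $e$ changes, and $\fP$ increases by at most $Cc_0N$. A small $c_0$ completes the proof.
\end{proof}

\subsection{Cubic coercivity near the critical scale}

\begin{proposition}\label{prop:local}
There are $K,A_0,c_1>0$ such that, if $|t|\le L$ and $K(\log N/N)^{1/3}\le A\le A_0$, then
\[
\E\max_{v\in\cV:\ A\le J|v|\le2A}\Bigl(\frac12\log\frac{\cZ_v}{\cZ^2}+c_1NA^3\Bigr)_+\le2\Delta+C\log N .
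\]
\end{proposition}

\begin{proof}
We treat the two signs of $v$ separately. In each case we choose $p$, $\delta$, a trial $\fP_*$ for $\cZ$, and trials $\fP_v$ for $\cZ_v$, all with $\varrho_1=e=0$ and parameters $O(A)$. Write $\bar\lambda=\lambda(\fA)\in[c,2/3]$. Since $\omega_2-1/J=O(N^{2/3})$, Lemma~\ref{lem:exp}(c) gives
\begin{equation}\label{eq:cubic}
\E\fP_v=\Phi+\tfrac16\omega_3(\cT+\bar\lambda\varrho_3)+O(N^{2/3}A^2+NA^4).
\end{equation}
The error is an arbitrarily small multiple of $NA^3$ if $K$ is large and $A_0$ is small.

For $v>0$, take $p=1/2$ and $\delta=0$. The trial for $\cZ$ has $D_1=0$, so that $\E\fP_*=\Phi$. For $\cZ_v$, take $D_1=D_2=2Jv/3$ and $\theta=D_2/2$. Then
\[
\cT+\bar\lambda\varrho_3=\Bigl(-\frac32+\frac{15}8\bar\lambda\Bigr)D_2^3\le-\frac14D_2^3 .
\]

For $v<0$, take $\delta=2A$ and $p=K^2\log N/(NA^3)\le1/K$. The trial for $\cZ$ has $D_1=p\delta/(1-p)$, and thus $\varrho_2=-p\delta^2/(1-p)$. By Lemma~\ref{lem:exp}(b),
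\[
|\E\fP_*-\Phi|\le CpNA^3=CK^2\log N .
\]
For $\cZ_v$, take $D_2=Jv/(1+\bar\lambda/4)$ and $\theta=\bar\lambda D_2/4$. Let $D_1$ solve $\varrho_1=0$, that is, $D_1-\theta=x(D_1+D_2+2\delta)$. Then $D_1=\theta+O(pA)$. For large $K$, the eigenvalues $D_1-D_2$ and $D_1+D_2+2\delta$ of $\Gamma$ are positive. From \eqref{eq:T} and the definition of $\varrho_3$,
\[
\cT=2\theta^3-6\theta^2D_2+O(pA^3),\qquad\varrho_3=3\theta D_2(D_2+\theta)+O(pA^3).
\]
Since $D_2<0$, it follows that $\cT+\bar\lambda\varrho_3\le-\frac38\bar\lambda^2|D_2|^3+O(pA^3)$.

Thus there is $c_1>0$ such that, for all large $K$ and small $A_0$, both cases satisfy
\[
\E[\fP_v-\fP_*]\le-3c_1NA^3,\qquad pNA^3\ge K^2\log N .
\]
By Lemma~\ref{lem:exp}(a), the random part of $\fP_v-\fP_*$ is a sum of $N$ independent variables bounded by $CA^2$. Hoeffding's lemma gives, for large $K$ and small $A_0$,
\[
\E\exp\bigl(p(\fP_v-\fP_*+c_1NA^3)\bigr)\le\exp(-2c_1pNA^3+Cp^2NA^4)\le N^{-2}.
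\]
Now fix $K$ and $A_0$, and apply Lemma~\ref{lem:GT} with $\upsilon_*=0$ and $\upsilon_v=c_1NA^3$. Using $\log(1+y)\le y$ and $1/p\le N$, we obtain
\[
\E\max\Bigl\{\log\cZ,\ \max_v\Bigl(\frac12\log\cZ_v+c_1NA^3\Bigr)\Bigr\}\le\E\fP_*+\frac{|\cV|}{pN^2}+C\le\Phi+C\log N .
\]
Subtract $\E\log\cZ$, and add the bounds for the two signs.
\end{proof}

\section{Preliminary overlap tails}\label{sec:conc}

Set
\[
\eta\coloneqq N^{-1/3},\qquad M_j\coloneqq\nu\bigl[(1+|X_{12}|)^j\bigr],\qquad\Delta_1\coloneqq\Delta+\log N,\qquad\Delta_2\coloneqq\Delta+\sqrt{N\log N}.
\]
Since $|X_{12}|\le C/\eta$, we have $\eta M_{j+1}\le CM_j$.

\subsection{A rough bound by Gronwall's inequality}\label{sec:rough}

\begin{lemma}\label{lem:rough}
If $|t|\le L$, then $\Delta\le CN/\log N$ and
\begin{equation}\label{eq:cutoff}
\nu\bigl(|S_{12}|/N\ge C(\Delta_2/N)^{1/4}\bigr)\le CN^{-10}.
\end{equation}
\end{lemma}

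\begin{proof}
Assume at first only that $t\le L$. The variables $\log\cZ$ and $\log\cZ_v$ are $C\sqrt N$-Lipschitz in the Gaussian disorder and have bounded differences in the fields $h_i$. With probability at least $1-N^{-10}$, all of them are therefore within $C\sqrt{N\log N}$ of their means. On this event, Proposition~\ref{prop:global} gives
\begin{equation}\label{eq:roughv}
\cZ_v/\cZ^2\le\exp\bigl(C\Delta_2-cN(\tau_+s+s^2)^2\bigr),\qquad v\ge-2m-c_0N .
\end{equation}
The kernel $O=S_{12}+m$ is positive semidefinite, and so are its powers. Hence $\langle e^{-\theta O}\rangle\le\langle e^{\theta O}\rangle$ for $\theta\in(0,1)$. For $v<-2m-c_0N$, Markov's inequality and \eqref{eq:roughv} then yield
\[
\cZ_v/\cZ^2\le e^{-\theta(c_0N-1)}\langle e^{\theta S_{12}}\rangle\le\exp\bigl(C\Delta_2-c_0\theta N+C\theta^{4/3}N\bigr).
\]
With $\theta$ a small constant, this extends \eqref{eq:roughv} to all $v\in\cV$. Summing over $v$, and now writing $s=|S_{12}|/N$, we get
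\[
\nu\bigl(N(\tau_+s+s^2)^2\ge C\Delta_2\bigr)\le CN^{-10}.
\]
This implies \eqref{eq:cutoff}.

Next keep the sites fixed, and let the coupling increase from $0$ to $J$. By \eqref{eq:Delta} and the last display, $|\partial_\tau\Delta_2|\le C_1\Delta_2/\tau^2$ as long as $\tau>0$. Hence $\Delta_2\le e^{C_1/\tau}\sqrt{N\log N}$, which equals $N^{3/4}\sqrt{\log N}$ at $\tau=4C_1/\log N$. The remaining interval of $\tau$ has length $O(1/\log N)$, and on it we use $|\partial_\tau\Delta|\le CN$.
\end{proof}

\subsection{Tails on the critical scale}

\begin{lemma}\label{lem:tail}
If $|t|\le L$, then $\nu(|X_{12}|\ge y)\le C\Delta_1y^{-3}$ for all $y>0$. Moreover,
\begin{equation}\label{eq:moments}
M_2\le C\Delta_1^{2/3},\qquad M_3\le C\Delta_1\log N,\qquad\eta M_4\le C(\Delta_2/N)^{1/4}\Delta_1 .
\end{equation}
\end{lemma}

\begin{proof}
Let $A$ be as in Proposition~\ref{prop:local}. By Markov's inequality, outside an event of probability $C\Delta_1/(NA^3)$ we have $\cZ_v/\cZ^2\le e^{-c_1NA^3}\le N^{-2}$ whenever $A\le J|v|\le2A$. If $\widehat S$ is the integer nearest to $S_{12}$, it follows that
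\[
\nu\bigl(A\le J|\widehat S|\le2A\bigr)\le C\Delta_1/(NA^3).
\]
Sum over dyadic values of $A$, and use Lemma~\ref{lem:rough} for $J|\widehat S|\ge A_0$. Since $J|S_{12}|$ is comparable to $\eta|X_{12}|$, this proves the tail bound for $y^3\ge C\log N$. For smaller $y$ it is trivial. Finally, integrate the tail bound up to the cutoff $C\eta^{-1}(\Delta_2/N)^{1/4}$ given by \eqref{eq:cutoff} to obtain \eqref{eq:moments}.
\end{proof}

\section{Cavity expansions}\label{sec:cav}

Throughout this section, $|t|\le L$.

\subsection{Replica sums}

We organize repeated Gaussian integration by parts using polynomials in the number of replicas. The notation resembles that of the replica method, but it involves only finite sums.

Fix $k\ge0$. A \emph{replica sum} $G$ is a finite linear combination of expressions $\sum_{a_1,\dots,a_j\le n}g$. The summand $g$ is a function of $\sigma^1,\dots,\sigma^k,\sigma^{a_1},\dots,\sigma^{a_j}$, and may depend on which of the indices $1,\dots,k,a_1,\dots,a_j$ coincide. Grouping the terms by these coincidences shows that $\nu[G]$ is a polynomial in $n$ for $n\ge k$. We let $\hn[G]$ be its value at $n=0$. Three rules will be used.

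First, $\hn[G]$ is a fixed linear combination of expectations of single summands. So if every summand is $O((1+|X|)^d)$, where $|X|$ is the largest absolute value of an overlap involved, then $\hn[G]=O(M_d)$.

Second, any identity valid for all large $n$ may be used under $\hn$, and $n$ times a replica sum contributes zero. We write $\equiv$ for equality up to such terms.

Third, consider a Gaussian interpolation $\nu_u$ whose covariance has $u$-derivative $\dot C_{ab}$, with $\dot C_{11}$ constant. Put $U=\sum_{a<b\le n}\dot C_{ab}$. Then
\begin{equation}\label{eq:ibp}
\frac{\dd}{\dd u}\hn_u[G]=\hn_u[GU].
\end{equation}
Indeed, if $G$ is a function of $j$ fixed replicas, the right-hand side equals
\[
\nu_u\Bigl[G\Bigl(\sum_{a<b\le j}\dot C_{ab}-j\sum_{a\le j}\dot C_{a,j+1}+\frac{j(j+1)}2\dot C_{j+1,j+2}\Bigr)\Bigr],
\]
which is the usual formula \cite[Section 1.4]{Tal}. The general case follows by grouping terms. A constant may be dropped from $\dot C$. In our applications $|\dot C_{ab}|\le C$, so by Gronwall's inequality the expectations of a nonnegative function under the measures $\nu_u$ are all comparable.

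If $k=0$ and every term of $G$ has a summed index, then $\nu[G]$ is divisible by $n$. In that case $\hn[G/n]$ is defined and obeys the same rules. For instance,
\begin{equation}\label{eq:ibpZ}
\frac{\dd}{\dd u}\E\log\cZ(u)=\frac12\dot C_{11}+\hn_u[U/n].
\end{equation}
This lets us treat observables and the free energy together. In this section, \emph{either $f$ is a test function and $\chi=0$, or $f=1/n$, $\nabla f=0$ and $\chi=1$.}

For $n\times n$ arrays, taken with zero diagonal, put
\[
V\cdot V'=\sum_{a<b}V_{ab}V'_{ab},\qquad r_a(V)=\sum_{b\ne a}V_{ab},\qquad r(V)=\frac12\sum_ar_a(V).
\]
We call $r_a(V)$ and $r(V)$ the \emph{row sums} of $V$. Define symmetric operators by $(\cR V)_{ab}=r_a(V)+r_b(V)$ and $(\cJ V)_{ab}=r(V)$. We write $X^2$ for the off-diagonal part of the matrix square, and $X\circ X$ for the entrywise square.

Given a site $\fs$, let $\eps_1,\eps_2,\ldots$ be spins that are independent with mean $\tanh Y$, conditionally on $Y$. Put $\xi_{ab}=w\eps_a\eps_b-m(\fs)$ and $\dot\eps_a=\eps_a-\tanh Y$. Then $\xi$ is centered, and
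\[
V\cdot\xi=w\sum_{a<b}V_{ab}\dot\eps_a\dot\eps_b+w\tanh Y\sum_ar_a(V)\dot\eps_a+\bigl(w\tanh^2Y-m(\fs)\bigr)r(V).
\]
Given $Y$, the second and third moments of $\dot\eps_a$ are $\sech^2Y$ and $-2\tanh Y\sech^2Y$. Hence $\E[(V\cdot\xi)(V'\cdot\xi)]=V\cdot\mathsf K_\fs V'$, where
\[
\mathsf K_\fs=\omega_2(\fs)+\omega'(\fs)\cR+\omega''(\fs)\cJ,\quad\omega'(\fs)=w^2\E\tanh^2Y\sech^2Y,\quad\omega''(\fs)=w^2\Var(\tanh^2Y).
\]
A product of three factors $\dot\eps_a\dot\eps_b$ has zero mean unless the three edges coincide or form a triangle. Therefore
\begin{equation}\label{eq:kappa}
\kappa_\fs(V,X)\coloneqq\tfrac12\E\bigl[(V\cdot\xi)(X\cdot\xi)^2\bigr]=\omega_3(\fs)\,V\cdot\bigl(X^2+\lambda(\fs)X\circ X\bigr)+\cdots,
\end{equation}
where the omitted terms are replica sums, linear in $V$ and quadratic in $X$, each of which has a row sum of $V$ or of $X$ as a factor. We write $\mathsf K,\kappa,\omega',\omega''$ for the sums over the sites of the system. Note that $\omega'\ge cN$.

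\subsection{Integration by parts for the overlaps}

A replica sum of functions of $X$ has \emph{degree $d$} if its summands and their first two derivatives are $O((1+|X|)^d)$. For an array $V$ of such sums, let $\dv V=\sum_{a<b}\partial_{ab}V_{ab}$.

\begin{lemma}\label{lem:SD}
If $V$ has degree $d$, possibly with a prefactor $1/n$ as above, then
\begin{equation}\label{eq:SDN}
\omega_3^{-2/3}\,\hn\bigl[V\cdot(J^{-1}-\mathsf K)X\bigr]=\omega_2^{-1}\,\hn[\dv(\mathsf KV)]+\omega_3^{-1}\,\hn[\kappa(V,X)]+O(\eta M_{d+3}).
\end{equation}
\end{lemma}

\begin{proof}
Put $\rho=\omega_3^{1/3}/\omega_2=O(\eta^2)$, so that $X=\rho S$. Fix $i$, and let
\[
\xi_{ab}=w_i\sigma_i^a\sigma_i^b-m(\fs_i),\qquad S^-=S-\xi,\qquad X^-=\rho S^- .
\]
Let $\nu_0$ correspond to the system with site $i$ removed and the same $J$, together with an independent spin in the field $Y_i$. Interpolate the covariances linearly between $\nu_0$ and $\nu_1=\nu$. By \eqref{eq:cov},
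\[
U=JS^-\cdot\xi+\tfrac J2\,\xi\cdot\xi,
\]
and the entries of $JS^-$ are $O(\eta|X^-|)$.

Expand $\hn_u[V(X^-+\rho\xi)\cdot\xi]$ to second order in $u$ using \eqref{eq:ibp}, and expand $V$ to first order in $\rho\xi$. Under $\nu_0$, the array $\xi$ is centered and independent of $X^-$. This gives
\begin{equation}\label{eq:site}
\hn[V\cdot\xi]=\hn_0\bigl[\rho\dv(\mathsf K_{\fs_i}V)+V\cdot\mathsf K_{\fs_i}JS^-+\kappa_{\fs_i}(V,JS^-)\bigr]+O(\eta^3M_{d+3}),
\end{equation}
with $V$ evaluated at $X^-$ on the right.

If $G$ and its first derivatives have summands $O((1+|X|)^j)$, the same interpolation shows that $\hn[G(X)]-\hn_0[G(X^-)]=O(\eta^2M_{j+2})$, because the term linear in $\xi$ vanishes. Each term on the right of \eqref{eq:site} already carries a factor $O(\eta)$. We may therefore replace $(\hn_0,X^-,S^-)$ there by $(\hn,X,S)$, within the same error. Summing over $i$ gives
\[
\hn\bigl[V\cdot(J^{-1}-\mathsf K)JS\bigr]=\rho\,\hn[\dv(\mathsf KV)]+\hn[\kappa(V,JS)]+O(M_{d+3}).
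\]
Now substitute $JS=(J\omega_2)\omega_3^{-1/3}X$, divide by $(J\omega_2)\omega_3^{1/3}$, and use $J\omega_2=1+O(\eta)$.
\end{proof}

The operator $J^{-1}-\mathsf K$ remains of order $N$ on row sums. This makes them smaller, in the mean, than individual overlaps.

\begin{lemma}\label{lem:row}
\begin{enumerate}
\item[(a)] If every summand of $G$ is a function of degree $d$ times a row sum of $X$, then $\hn[G]=O(\eta M_{d+2})$. The same holds for $\hn[G/n]$ when it is defined.
\item[(b)] Both $\hn[f\,X\cdot\cJ X]$ and $\hn[f\,X\cdot\cR X]$ are $O(\eta^2M_4+\chi\eta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\1$ be the array of ones, and let $\1^a$ be the indicator of the edges containing $a$. Thus $r(X)=\1\cdot X$ and $r_a(X)=\1^a\cdot X$. Counting gives
\[
\cR\1=2(n-1)\1,\quad\cJ\1=\tbinom n2\1,\quad\cR\1^a=(n-2)\1^a+2\,\1,\quad\cJ\1^a=(n-1)\1 .
\]
With $\mu=J^{-1}-\omega_2+2\omega'\ge cN$, it follows that
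\begin{equation}\label{eq:mass}
(J^{-1}-\mathsf K)\1\equiv\mu\1,\qquad(J^{-1}-\mathsf K)\1^a\equiv\mu\1^a+(\omega''-2\omega')\1 .
\end{equation}

For (a), group the indices outside the row sum by their coincidences. It then suffices to bound $\hn[g\,r(X)]$ and $\hn[g\,r_1(X)]$, where $g$ has degree $d$ and depends on fixed replicas. Apply \eqref{eq:SDN} to $V=g\1$, and then to $V=g\1^1$. The right-hand side is $O(M_{d+2})$, while $\omega_3^{-2/3}\mu\ge c/\eta$.

For (b), apply \eqref{eq:SDN} with $d=1$ to $V=f\cJ X=f\,r(X)\1$, and then to $V=f\cR X=f\sum_ar_a(X)\1^a$. In the first case,
\[
\dv(\mathsf KV)=\nabla f\cdot\mathsf K\cJ X+f\Tr(\mathsf K\cJ).
\]
The trace is a polynomial divisible by $n$, so it contributes $O(\chi)$ to \eqref{eq:SDN}. Every other term on the right of \eqref{eq:SDN} is a row sum of $X$ times a function of degree at most two, and contributes $O(\eta M_4)$ by (a). The same holds in the second case. We conclude by \eqref{eq:mass}.
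\end{proof}

\subsection{Adding one site}

\begin{proposition}\label{prop:step}
Let $\fA$ and $\fA'$ be systems with the same parameter $t\in[-L,L]$. Suppose that $\fA$ has $N$ sites, and that $\fA'$ has these sites and one more site $\fs$. Mark the quantities of $\fA'$ with a prime. For every test function $f$,
\begin{align}
\bigl|\nu'[f(X')]-\nu[f(X)]\bigr|&\le\frac CN\bigl(\eta M_4+|\lambda(\fs)-\lambda(\fA)|M_3\bigr),\label{eq:stepf}\\
|\Delta'-\Delta|&\le\frac CN\bigl(1+\eta M_4+|\lambda(\fs)-\lambda(\fA)|M_3\bigr).\label{eq:stepD}
\end{align}
\end{proposition}

\begin{proof}
Let $\nu_0$ correspond to $\fA$ together with an independent spin of type $\fs$, and interpolate the covariances linearly between $\nu_0$ and $\nu'$. We have $S'=S+\xi$, and by \eqref{eq:cov} we may take
\[
\dot C_{ab}=\tfrac{J'}2(S_{ab}+\xi_{ab})^2-\tfrac J2S_{ab}^2 .
\]
Since $t$ is unchanged,
\begin{equation}\label{eq:vartheta}
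\vartheta\coloneqq\frac1{J'}-\frac1J=\omega_2(\fs)-\frac23\,t\,\omega_3(\fs)\,\omega_3^{-1/3}+O(\eta^4).
\end{equation}
Put $y=JS=(1+O(\eta))\omega_3^{-1/3}X$ and $\rho=\omega_3^{1/3}/\omega_2$. Up to summands $O(\eta^4(1+|X|)^2)$,
\begin{align*}
U&=y\cdot\xi-\frac\vartheta2\,y\cdot y+\frac J2\,\xi\cdot\xi,\\
f(X')&=f(X)+\rho\,\xi\cdot\nabla f+\Bigl(\frac{\omega_3(\fs)}{3\omega_3}-\frac{\omega_2(\fs)}{\omega_2}\Bigr)X\cdot\nabla f .
\end{align*}

Let $I=\nu'[f(X')]-\nu[f(X)]$ if $f$ is a test function, and $I=\Delta-\Delta'$ if $f=1/n$. In the second case, $\frac12\dot C_{11}$ is the change in $\frac J4(W-m)^2$, so \eqref{eq:ibpZ} gives $I=\int_0^1\hn_u[U/n]\,\dd u$. In both cases, Taylor's formula in $u$ yields
\[
I=\hn_0\Bigl[f(X')-f(X)+f(X')\Bigl(U+\frac{U^2}2+\frac{U^3}6\Bigr)\Bigr]+O(\eta^4M_4).
\]
Insert the two expansions. The terms carrying four or more powers of $\eta$ contribute $O(\eta^4M_4)$, and the terms linear in $\xi$ vanish. The term $\frac J2f\,\xi\cdot\xi$ contributes $O(\chi\eta^3)$, because $\E\,\xi\cdot\xi$ is divisible by $n$. Hence
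\begin{align*}
I={}&\Bigl(\frac{\omega_3(\fs)}{3\omega_3}-\frac{\omega_2(\fs)}{\omega_2}\Bigr)\hn[X\cdot\nabla f]+J\,\hn[\nabla f\cdot\mathsf K_\fs X]\\
&+\frac12\hn\bigl[f\,y\cdot(\mathsf K_\fs-\vartheta)y\bigr]+\frac13\hn[f\,\kappa_\fs(y,y)]+O(\eta^4M_4+\chi\eta^3).
\end{align*}

Within this error, we may replace $\mathsf K_\fs$ by $\omega_2(\fs)$. For the second term this follows from Lemma~\ref{lem:row}(a), and for the third from Lemma~\ref{lem:row}(b). The second term then cancels the part $-\omega_2(\fs)/\omega_2$ of the first. In the third term we use \eqref{eq:vartheta}. In the fourth we use \eqref{eq:kappa} and Lemma~\ref{lem:row}(a) with $d=2$. We arrive at
\begin{equation}\label{eq:increment}
I=\frac{\omega_3(\fs)}{3\omega_3}\,\hn\Bigl[X\cdot\nabla f+f\,X\cdot\bigl(tX+X^2+\lambda(\fs)X\circ X\bigr)\Bigr]+O(\eta^4M_4+\chi\eta^3).
\end{equation}

Now apply \eqref{eq:SDN} to the dilation field $V=fX$. We have
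\[
\omega_3^{-2/3}(J^{-1}-\mathsf K)=-t-\omega_3^{-2/3}(\omega'\cR+\omega''\cJ),\qquad\dv(\mathsf KV)=\nabla f\cdot\mathsf KX+f\Tr\mathsf K .
\]
In the first formula the coefficients of $\cR$ and $\cJ$ are $O(1/\eta)$, so these terms contribute $O(\eta M_4+\chi)$ by Lemma~\ref{lem:row}(b). Lemma~\ref{lem:row}(a) removes the remaining row sums. Thus
\begin{equation}\label{eq:dilation}
\hn\Bigl[X\cdot\nabla f+f\,X\cdot\bigl(tX+X^2+\lambda(\fA)X\circ X\bigr)\Bigr]=O(\eta M_4+\chi).
\end{equation}
Substituting \eqref{eq:dilation} into \eqref{eq:increment} proves both estimates.
\end{proof}

\section{Existence and universality of the scaling limit}\label{sec:exist}

\subsection{Closing the moment estimates}

\begin{proposition}\label{prop:log}
Every $(\lambda,L)$-critical system satisfies $\Delta\le C\log N$. Consequently,
\begin{equation}\label{eq:final}
\nu(|X_{12}|\ge y)\le\frac{C\log N}{y^3},\qquad M_3\le C\log^2N,\qquad\eta M_4\le CN^{-1/9}.
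\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:X}, a list of sites forms a system with parameter $t$ exactly when
\begin{equation}\label{eq:slack}
\Theta\coloneqq\omega_2-m-t\,\omega_3^{2/3}\ge0 .
\end{equation}
Order the sites so that $d_j=d(\fs_j)$ is nondecreasing. Then $\sum_{i\le j}d_i\le Lj^{2/3}$ for every $j\le N$. So for a large constant $L_1\ge L$, the first $j$ sites form a $(\lambda,L_1)$-critical system $\fA_j$ with parameter $-L_1$. Also $|\lambda(\fA_j)-\lambda|\le Cj^{-1/3}$.

Write $E_j=\Delta_1(\fA_j)$ and $A_j=(\Delta_2(\fA_j)/j)^{1/4}$. For $j$ larger than a constant, \eqref{eq:stepD} and \eqref{eq:moments} give
\begin{equation}\label{eq:rec}
E_{j+1}\le\Bigl(1+\frac{CA_j}j+C(d_{j+1}+j^{-1/3})\frac{\log j}j\Bigr)E_j+\frac Cj .
\end{equation}
By Chebyshev's sum inequality, $\sum_{j\le N}d_j/j\le CN^{-1/3}\log N$. Hence the sum over $j<N$ of the last term in the parentheses is bounded by a constant.

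Lemma~\ref{lem:rough} gives $A_j\le C(\log j)^{-1/4}$, so \eqref{eq:rec} implies $E_j\le C\sqrt j$. This improves the bound on $A_j$ to $C(\log j/j)^{1/8}$. A second use of \eqref{eq:rec} gives $E_N\le C\log N$.

Finally, raise the parameter of $\fA_N$ from $-L_1$ to $t$. By \eqref{eq:Delta} and \eqref{eq:moments}, $\partial_t\Delta_1\le CM_2\le C\Delta_1^{2/3}$, so $\Delta_1$ stays below $C\log N$. Lemma~\ref{lem:tail} now yields \eqref{eq:final}.
\end{proof}

\subsection{The Cauchy argument: Proof of Theorem~\ref{thm:univ}}

Choose a site $\fs$, with weight $w$ and field law $\pi$, such that $\lambda(\fs)=\lambda$ and $m(\fs)\le\omega_2(\fs)$. Enlarge $L$ so that $\fs$ is $L$-bounded. For a large constant $K_0$, let $\fs_j^*$ be the site with weight $w$ and field law
\[
(1-\epsilon_j)\pi+\epsilon_j\delta_0,\qquad\epsilon_j=\min(1,K_0j^{-1/3}).
\]
The Gaussian Poincar\'e inequality is strict for $\tanh$, so $\E\tanh^2(\sqrt wZ)<w\,\E\sech^4(\sqrt wZ)$. Therefore
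\[
\omega_2(\fs_j^*)-m(\fs_j^*)\ge c\,\epsilon_j,\qquad|\lambda(\fs_j^*)-\lambda|\le C\epsilon_j .
\]
Fix $K_0$ so large that, for $|t|\le L$ and all large $j$, appending $\fs_j^*$ to any list of $j-1$ sites increases $\Theta$ in \eqref{eq:slack} by at least $j^{-1/3}$. In particular, for large $j$ the sites $\fs_1^*,\dots,\fs_j^*$ form a system with parameter $t$. We call it the \emph{reference system}.

Let $\fA$ be $(\lambda,L)$-critical, with $N$ sites and parameter $t$. Appending $\fs_{N+1}^*,\dots,\fs_j^*$ gives a system $\fA^{(j)}$ with the same parameter. These systems and the reference systems are all $(\lambda,L')$-critical, for one constant $L'$. By \eqref{eq:stepf} and \eqref{eq:final}, the value of $\nu[f(X)]$ changes from $\fA^{(j)}$ to $\fA^{(j+1)}$ by at most
\[
Cj^{-1}\bigl(j^{-1/9}+j^{-1/3}\log^2j\bigr)\le Cj^{-10/9}.
\]
It therefore converges as $j\to\infty$. The limit $\mathcal L_t(f)$ is within $CN^{-1/9}$ of the value for $\fA$.

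We claim that $\mathcal L_t(f)$ does not depend on $\fA$. The system $\fA^{(j)}$ and the reference system with $j$ sites differ only in their first $N$ sites. Remove these sites one at a time from each of the two systems, keeping $t$ fixed. For large $j$, all the intermediate lists satisfy \eqref{eq:slack}, since $\Theta\to\infty$, and they are critical with a common constant. By \eqref{eq:stepf} and \eqref{eq:final}, the $2N$ removals change $\nu[f(X)]$ by at most $CNj^{-1}\log^2j$ in total. This tends to zero as $j\to\infty$, and the claim follows.

Next, every $(\lambda,L)$-critical system, and every reference system, satisfies
\begin{equation}\label{eq:uniform}
\nu(|X_{12}|\ge y)\le Cy^{-3}\log y,\qquad y\ge2 .
\end{equation}
We may assume that $y$ is large. For $N\le y^{27}$, this is \eqref{eq:final}. For $N>y^{27}$, take a test function $f$ between the indicators of $\{|X_{12}|\ge y\}$ and $\{|X_{12}|\ge y/2\}$. Then $\nu[f]$ is within $Cy^{-3}$ of its value in the reference system with $\lceil y^{27}\rceil$ sites, to which \eqref{eq:final} applies.

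By \eqref{eq:uniform}, the arrays of the reference systems are tight. They therefore converge in distribution to an exchangeable array $X^{\lambda,t}$ with $\E f(X^{\lambda,t})=\mathcal L_t(f)$. This proves \eqref{eq:rate}. Applying \eqref{eq:rate} with a larger $L$ shows that the law does not depend on $L$, $\fs$ or $K_0$. Finally, $\mathcal L_t(f)$ is continuous in $t$, since it is a locally uniform limit of continuous functions. \qed

\subsection{The SK model: Proof of Theorem~\ref{thm:main}}\label{sec:SK}

On the AT line,
\[
\partial_q\bigl(q-\E\tanh^2(h+\beta\sqrt qZ)\bigr)=1-\alpha+2\beta^2\E\tanh^2Y\sech^2Y>0 .
\]
So $q$, $\alpha$, $\gamma$ and $\lambda$ are smooth near $(\beta,h)$. Also $\beta^2(1-q)=\beta^2\E\sech^2Y>\alpha=1$. The inequality $\beta^2(1-q)>1$ implies $h<\beta^2q$; see \cite{Lop}, or the first step in the proof of \cite[Lemma 2.1]{KN}.

Thus, for parameters near $(\beta,h)$, the weight $w=\beta^2q$ and the constant field $h$ define a site $\fs$. It satisfies $\omega_2(\fs)=\alpha\,m(\fs)$, and in particular $\lambda\in\Lambda$. The SK model at $(\beta_N,h_N)$ consists of $N$ copies of the corresponding site, with $J=1/m$. For this system, \eqref{eq:X} reads
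\[
X_{ab}=\frac{\gamma_N}{\alpha_N}N^{1/3}(R_{ab}-q_N),\qquad t_N=\frac{\beta_N^2}{\gamma_N^2}N^{1/3}(\alpha_N-1)\to t .
\]
Each site has $d(\fs)=O(N^{-1/3})$, so the system is $(\lambda,L)$-critical for some $L$. Theorem~\ref{thm:univ} gives \eqref{eq:main}, and \eqref{eq:uniform} gives the convergence of moments.

The random measures $\langle\delta_{X_{12}}\rangle$ are tight by \eqref{eq:uniform}. For bounded continuous $\varphi_1,\dots,\varphi_j$, the joint moments
\[
\E\prod_l\braket{\varphi_l(X_{12})}=\nu\Bigl[\prod_l\varphi_l(X_{2l-1,2l})\Bigr]
\]
converge. Hence these measures converge in distribution. The mean of the limiting measure has positive variance by \eqref{eq:covX} below, so the limit is not deterministic.

Finally, with $Q_{ab}=R_{ab}-q_N$, the left-hand side of \eqref{eq:chi} equals $N^{2/3}\nu[Q_{12}^2-2Q_{12}Q_{13}+Q_{12}Q_{34}]$. So \eqref{eq:chi} also follows from \eqref{eq:covX}. \qed

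\section{Proof of the properties of the limit}\label{sec:prop}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
(i) We pass to the limit along the reference systems. By \eqref{eq:final}, $\eta M_3\to0$, and by \eqref{eq:uniform}, quadratic expressions in $X$ are uniformly integrable. Lemma~\ref{lem:row}(a) gives $\hn[f\,r_1(X)]\to0$, which is \eqref{eq:GG}.

Let $P$ be the indicator of the edge $\{1,2\}$ plus $\frac12(\1^1+\1^2)+\1$. Its entries are the numbers $P_{ab}$ of the statement. Each $r_a(P)$ equals $3n/2$ or $n$, so $\mathsf KP\equiv\omega_2P$. Apply \eqref{eq:SDN} to $V=fP$, and use \eqref{eq:kappa} and Lemma~\ref{lem:row}(a). This gives
\[
\hn\Bigl[P\cdot\nabla f+f\,P\cdot\bigl(tX+X^2+\lambda(\fA)X\circ X\bigr)\Bigr]=O(\eta M_3).
\]
For any array $V$, we have $P\cdot V=V_{12}+\frac12(r_1(V)+r_2(V))+r(V)$. Moreover,
\[
r_a(X^2)=\sum_bX_{ab}\,r_b(X)-r_a(X\circ X).
\]
Discard the terms containing a row sum of $X$, by Lemma~\ref{lem:row}(a). Under $\hn[f\,\cdot\,]$, the sums $(X^2)_{12}$, $r_a(X\circ X)$ and $r(X\circ X)$ evaluate to $\mathcal B$, $\mathcal A_a$ and $\mathcal A$. Since $\lambda(\fA)\to\lambda$, we obtain \eqref{eq:SD}.

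(ii) By exchangeability, \eqref{eq:SD} holds with any edge of $\{1,\dots,k\}$ in place of $\{1,2\}$. Hence
\[
\bigl|\E\,(1+\tfrac12\cR+\cJ)\nabla f\bigr|\le C\|f\|_\infty ,
\]
where the operators now act on $k\times k$ arrays. There $\cR$ and $\cJ$ are positive semidefinite, so $|\E\,\partial_{ab}f|\le C\|f\|_\infty$ for all $a<b\le k$. A probability measure whose distributional partial derivatives are finite measures has a density \cite[Lemma 2.1.1]{Nua}.

In particular, $\varsigma\coloneqq\E X_{12}^2>0$. Apply \eqref{eq:GG} with $f=1$ and, after truncation, with $(k,f)=(2,X_{12})$ and $(3,X_{23})$. This gives
\begin{equation}\label{eq:covX}
\E X_{12}=0,\qquad\E X_{12}X_{13}=\varsigma/2,\qquad\E X_{12}X_{34}=\varsigma/3>0 .
\end{equation}
Suppose that $X$ is Gaussian. We may then take $k=2$ and $f=X_{12}^2$ in \eqref{eq:SD}. Odd moments vanish, and Wick's formula with \eqref{eq:covX} yields
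\[
0=\E\Bigl[X_{12}^2\bigl(-2X_{13}X_{23}+\lambda X_{12}^2-(1-\lambda)(2X_{12}^2-6X_{13}^2+3X_{34}^2)\bigr)\Bigr]=\frac{11\lambda-8}3\,\varsigma^2 .
\]
This is impossible, because $\lambda\le2/3$ by Lemma~\ref{lem:Lop}.

(iii) Let $k=4$, and let $V$ be the $4\times4$ array with $V_{12}=V_{34}=2$ and all other entries $-1$. Its row sums vanish, and $\sum_{a<b}V_{ab}^3=12$. Add the six versions of \eqref{eq:SD} with weights $V_{ab}$. The terms $\mathcal A_a$ and $\mathcal A$ cancel, and we get
\[
\E\Bigl[V\cdot\nabla f+f\sum_{a<b\le4}V_{ab}\bigl(tX_{ab}+\mathcal B_{ab}+\lambda X_{ab}^2\bigr)\Bigr]=0,
\]
where $\mathcal B_{ab}$ is the version of $\mathcal B$ for the edge $\{a,b\}$. Write the same equation for $\theta X$ with parameters $(\lambda',t')$, and eliminate the terms $\mathcal B_{ab}$. The density $\wp$ of $(X_{ab})_{a<b\le4}$ then satisfies, in the sense of distributions,
\[
(1-\theta^{-3})\,V\cdot\nabla\wp=\Pi\,\wp,\qquad\Pi=\sum_{a<b\le4}V_{ab}\Bigl(\Bigl(t-\frac{t'}\theta\Bigr)X_{ab}+(\lambda-\lambda')X_{ab}^2\Bigr).
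\]
Suppose that $\lambda\ne\lambda'$. On each line in the direction $V$, the function $\Pi$ is a quadratic polynomial with leading coefficient $12(\lambda-\lambda')$. If $\theta=1$, then $\wp=0$ almost everywhere. If $\theta\ne1$, then on almost every such line $\wp$ is a multiple of the exponential of a cubic polynomial, and integrability forces the multiple to vanish. Both conclusions contradict $\int\wp=1$.
\end{proof}

\appendix

\section{Proof of the bound for several partition functions}\label{app:GT}

\begin{proof}[Proof of Lemma~\ref{lem:GT}]
Let $O(\sigma,\sigma')=\sum_iw_i\sigma_i\sigma_i'$, and let $H^{\rm c}$ be the Gaussian part of $H$. Its covariance is $\frac J2O^2+(1-Jm)O$. Put $r=m-\delta/J\ge0$.

For each trial, let $\mathcal X$ be the set of $k$-tuples $\boldsymbol\sigma$ over which its partition function is summed, and put
\[
Q_{ll'}=r+\frac{\Gamma_{ll'}}J,\qquad\mathsf v=\frac J2\sum_{l,l'}(Q_{ll'}^2-r^2),\qquad\mathsf e=\frac J4\max_{\boldsymbol\sigma\in\mathcal X}\sum_{l,l'}\bigl(O(\sigma^l,\sigma^{l'})-Q_{ll'}\bigr)^2 .
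\]
We have $\mathsf v\ge0$, because $r\ge0$ and $\Gamma$ is positive semidefinite. Let $\E'$ be the expectation over independent variables $\mathsf y\sim N(0,\mathsf v)$ and $\zeta_1,\dots,\zeta_N\sim N(0,\Gamma)$. Let $\cZ_{(\ell)}(u)$ be the sum over $\mathcal X$ of the exponential of
\[
\sqrt u\Bigl(\sum_lH^{\rm c}(\sigma^l)+\mathsf y\Bigr)+\sqrt{1-u}\sum_{i,l}\sqrt{w_i}\bigl(\sqrt{1-\delta}\,z_i'+\zeta_{i,l}\bigr)\sigma_i^l+\sum_{i,l}h_i\sigma_i^l .
\]
Define
\[
F(u)=\sum_\ell\exp\Bigl(p\upsilon_\ell+(1-u)x_\ell\mathsf e_\ell-\frac{x_\ell^2\mathsf v_\ell}2\Bigr)\,\E'\bigl[\cZ_{(\ell)}(u)^{x_\ell}\bigr].
\]
Integrating out $\mathsf y$ shows that $F(1)$ is the sum on the left-hand side of the lemma.

We first show that $\E\log F(u)$ is nonincreasing. The variables $H^{\rm c}$ and $z'$ are common to all trials. The $u$-derivative of the covariance that they generate is
\[
\dot C_0(\boldsymbol\sigma,\boldsymbol\tau)=\frac J2\sum_{l,l'}\Bigl(\bigl(O(\sigma^l,\tau^{l'})-r\bigr)^2-r^2\Bigr).
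\]
Within one trial, with $\mathsf y$ and $\zeta$ included, the derivative is
\[
\dot C(\boldsymbol\sigma,\boldsymbol\tau)=\frac J2\sum_{l,l'}\Bigl(\bigl(O(\sigma^l,\tau^{l'})-Q_{ll'}\bigr)^2-r^2\Bigr).
\]
Sample $(\ell,\mathsf y,\zeta)$ in proportion to its contribution to $F(u)$. Then sample $\boldsymbol\sigma,\boldsymbol\tau$ independently from the Gibbs measure of $\cZ_{(\ell)}(u)$. Let $(\ell',\boldsymbol\sigma')$ be an independent copy of $(\ell,\boldsymbol\sigma)$, given the common variables. Gaussian integration by parts gives
\[
\frac{\dd}{\dd u}\E\log F(u)=\E\Bigl[x_\ell\Bigl(\frac12\dot C(\boldsymbol\sigma,\boldsymbol\sigma)-\mathsf e_\ell\Bigr)-\frac{x_\ell(1-x_\ell)}2\dot C(\boldsymbol\sigma,\boldsymbol\tau)-\frac{x_\ell x_{\ell'}}2\dot C_0(\boldsymbol\sigma,\boldsymbol\sigma')\Bigr].
\]
The constant terms $-r^2$ cancel, because $k_\ell x_\ell=p$ for every $\ell$. What remains of the first term is nonpositive by the definition of $\mathsf e_\ell$. What remains of the other two is nonpositive since $0<x_\ell\le1$. Hence $\E\log F(1)\le\E\log F(0)$.

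It remains to bound $F(0)$. When $k=2$, bound the indicator of $\mathcal X$ by $\exp(\theta(O(\sigma^1,\sigma^2)-m-v)+|\theta|)$. The sum over the spins and the expectation $\E'$ then factorize over the sites. So the term $\ell$ of $F(0)$ is at most $\exp(p(\upsilon_\ell+B_\ell))$, where
\[
B=\sum_i\psi_i(Y_i^\delta)+\frac{WD_1}2+\frac1k\Bigl(\mathsf e-\frac{x\mathsf v}2-\theta(m+v)+|\theta|\Bigr).
\]
For both kinds of trial,
\begin{align*}
\frac{\mathsf e}k&\le\frac J4(W-m)^2-\frac{(W-m)D_1}2+\frac{D_1^2+(\theta+e)^2}{4J}+C,\\
\frac{x\mathsf v}{2k}&=\frac m2\bigl(x(D_1+D_2)+p\delta\bigr)+\frac{x(D_1^2+D_2^2)-p\delta^2}{4J},\\
\frac{\theta(m+v)}k&=\frac{\theta m}2+\frac{\theta(D_2+\theta+e)}{2J}.
\end{align*}
Combining these gives $B\le\fP+C$.
\end{proof}

\section{The one-site expansion}\label{app:exp}

\begin{proof}[Proof of Lemma~\ref{lem:exp}]
We drop the index $i$. The logarithm of the spin sum in $\psi$ has bounded derivatives of every positive order in the fields and in $\theta$. Derivatives in $\Gamma$ are given by the heat equation. Hence $\psi(y)-\log2\cosh y$ is smooth in $(x,\delta,D_1,D_2,\theta,y)$, including at $x=0$, with bounded derivatives. Also $\partial_\delta\E\varphi(Y^\delta)=-\frac w2\E\varphi''(Y^\delta)$. The admissible $(\delta,D_1,D_2,\theta)$ form a convex set containing the origin, so it suffices to compute Taylor polynomials there.

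To first order,
\[
\psi(y)=\log2\cosh y+\frac w2\bigl(\delta+(\varrho_1-\delta)\tanh^2y\bigr)+O(A^2),
\]
which proves (a).

For the higher orders, we do not yet impose $\varrho_1=0$. Suppose first that $x$ and $n'$ are positive integers, and put $p=kx$ and $n=pn'$. Divide $n$ indices into $n'$ blocks, each made of $x$ ordered $k$-tuples. Let $\mathsf M$ be the array with the following entries:
\begin{itemize}
\item $-\delta$ between different blocks;
\item $D_1$ between equal positions of different tuples of one block;
\item $D_2$ between different positions of different tuples of one block;
\item $D_2+\theta$ within a tuple.
\end{itemize}
Then $\sum_{b\ne a}\mathsf M_{ab}^j=\varrho_j+n(-\delta)^j$ for every $a$. Expanding the integer powers and integrating out $\zeta$ gives the identity of formal power series
\begin{equation}\label{eq:gen}
(2\cosh y)^{-n}\,e^{-\frac{w\delta}2\partial_y^2}\,e^{n\psi(y)}=\E\exp\Bigl(w\sum_{a<b}\mathsf M_{ab}\eps_a\eps_b\Bigr),
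\end{equation}
where the spins $\eps_a$ are independent with mean $\tanh y$.

Each Taylor coefficient of either side is a polynomial in $x$, $n'$ and $\tanh y$. On the left this follows from the chain rule, and on the right from counting indices. So \eqref{eq:gen} holds coefficientwise for all real $x>0$ and $n'$. Differentiate it in $n$ at $n=0$, and average over $y=Y$. The left-hand side becomes the Taylor series of $\E\psi(Y^\delta)-\E\log2\cosh Y$.

On the right, put $\dot\eps_a=\eps_a-\tanh y$. Then
\[
\sum_{a<b}\mathsf M_{ab}\eps_a\eps_b=\sum_{a<b}\mathsf M_{ab}\dot\eps_a\dot\eps_b+(\varrho_1-n\delta)\sum_a\Bigl(\dot\eps_a\tanh y+\frac12\tanh^2y\Bigr).
\]
A moment involving the second sum is $\varrho_1-n\delta$ times a polynomial that vanishes at $n=0$. When $\varrho_1=0$, it does not contribute to the derivative. The first sum is centered, and its second and third moments are
\[
\frac12\sech^4y\sum_{a\ne b}\mathsf M_{ab}^2,\qquad\sech^6y\,\Tr\mathsf M^3+2\tanh^2y\sech^4y\sum_{a\ne b}\mathsf M_{ab}^3 .
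\]
This proves the expansion in (c) for both values of $k$, with $\cT=\partial_n\Tr\mathsf M^3|_{n=0}$.

For $k=2$, the eigenvalues of $\mathsf M$ are $\pm\theta-D_1$, each with multiplicity $n'(x-1)$; $x(D_1-D_2)-\theta-D_1$, with multiplicity $n'$; $\varrho_1$, with multiplicity $n'-1$; and $\varrho_1-n\delta$, once. For $\varrho_1=0$ this gives \eqref{eq:T}.

For $k=1$, the condition $\varrho_1=0$ means $D_1=p\delta/(1-p)$. The error in (b) is then a smooth function of $(p,\delta)\in[0,1/2]^2$, with bounded derivatives. By the expansion just proved, it is $O(\delta^3)$ for every $p$. It vanishes at $p=0$, where $\varrho_2=0$ and $\psi(y)=\E\log2\cosh(y+\sqrt{w\delta}\,Z)$. It is therefore $O(p\delta^3)$.
\end{proof}

\end{document}
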